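\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\sech}{sech}
\newcommand{\tg}{\widetilde g}
\newcommand{\tn}{\widetilde\nabla}
\newcommand{\tRm}{\widetilde{\Rm}}
\newcommand{\tRic}{\widetilde{\Ric}}

\begin{document}
\title[Weak--strong uniqueness]{Weak--strong uniqueness and finite propagation speed for complete Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53E20; Secondary 35A02}
\keywords{Ricci flow, strong uniqueness, pseudolocality, continuous dependence}

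\begin{abstract}
We prove that a complete Ricci flow whose curvature and injectivity radius obey an Osgood-type bound is the only smooth complete Ricci flow with its initial metric. No further condition is imposed on the initial metric or on the competing flow. The result holds in every dimension and on the whole interval where the bound is valid. The bound covers $|\Rm|+\inj^{-2}\le C/t$ for arbitrary $C$, and it allows growth of order $t^{-2+\varepsilon}$ in time together with quadratic growth in space. The main estimate is a pseudolocality theorem around an arbitrary background flow: up to exponentially small errors, disturbances travel at finite speed. We also obtain continuous dependence under locally smooth convergence of the initial metrics, and we show that the spatial growth condition is optimal for this conclusion.
\end{abstract}

\maketitle

\section{Introduction}

On a closed manifold, a solution of the Ricci flow
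\[
    \partial_tg=-2\Ric_g
\]
is determined by its initial metric \cite{Ham82}. On a noncompact manifold even the heat equation needs a growth condition for uniqueness, and most uniqueness theorems for the Ricci flow restrict both of the solutions being compared. Chen and Zhu \cite{CZ06} treated two complete flows of bounded curvature. Kotschwar \cite{Kot14,Kot17} gave a proof by energy estimates and allowed some unbounded curvature. Lee \cite{Lee25} treated two complete flows with $|\Rm|\le C/t$.

\emph{Strong uniqueness}, in the sense of Chen \cite{Chen09}, is uniqueness among all smooth complete flows. It holds on surfaces \cite{Top15} and for certain nonnegatively curved three-manifolds \cite{Chen09,Lee25}. Huang and Peng \cite{HP1} recently proved it for a short time, in every dimension, when the initial metric has Ricci curvature bounded below and injectivity radius bounded away from zero. They then extended Perelman's pseudolocality theorem \cite{Per02} to all complete flows \cite{HP2}.

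The argument in \cite{HP1} shows from the initial geometry that every complete flow satisfies $|\Rm|\le C/t$, and then applies Lee's theorem. It needs an initial metric that is almost Euclidean at a definite scale, and it ends when the time reaches the square of that scale. Many known solutions start from metrics that are not almost Euclidean at any uniform scale, see for example \cite{Hoc16,ST21,BCW19,Lai19}. We show here that no hypothesis on the initial metric is needed once one sufficiently regular solution exists. Statements of this kind are usually called weak--strong uniqueness theorems.

All flows below are smooth up to the endpoints of their time intervals, and a flow is \emph{complete} if each time slice is complete. We call $(a,b)$ an \emph{admissible pair} if $a:(0,T]\to[1,\infty)$ is nonincreasing, $b:[0,\infty)\to[1,\infty)$ is nondecreasing, and
\begin{equation}\label{eq:osgood}
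    \int_0^Ta(t)\,dt<\infty,\qquad \int_0^\infty\frac{dr}{b(r)}=\infty .
\end{equation}
A complete Ricci flow $\tg(t)$ on $M\times[0,T]$ is \emph{tame} if, for some $o\in M$ and some admissible pair,
\begin{equation}\label{eq:tame}
    |\Rm|_{\tg(t)}(x)+\inj_{\tg(t)}(x)^{-2}\le a(t)^2\,b\bigl(d_{\tg(t)}(o,x)\bigr)^2
    \quad\text{on}\quad M\times(0,T].
\end{equation}
The choice $a=Ct^{-1/2}$, $b=1$ gives the noncollapsed flows with curvature at most $C/t$. One may also take $a=Ct^{-\gamma}$ with $\gamma<1$ and $b(r)=(2+r)\log(2+r)$.

\begin{theorem}[Weak--strong uniqueness]\label{thm:main}
Let $n\ge2$ and let $\tg(t)$ be a Ricci flow on $M^n\times[0,T]$. Suppose that $\tg$, or its lift to some covering space of $M$, is tame. If $g(t)$ is any complete Ricci flow on $M\times[0,T']$ with $g(0)=\tg(0)$, then
\[
    g(t)=\tg(t)\qquad\text{for }0\le t\le\min\{T,T'\}.
\]
\end{theorem}

There is no smallness condition in this theorem, and the scalar curvature of the initial metric need not be bounded below. For noncollapsed initial metrics the injectivity radius can be dropped from \eqref{eq:tame}. Write $\mathcal R$ for scalar curvature, $\mu$ for Perelman's entropy, and $\nu(g,s):=\inf_{0<s'\le s}\mu(g,s')$.

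\begin{corollary}\label{cor:noncollapsed}
Let $(M^n,g_0)$ be complete, with $\Ric_{g_0}$ bounded below and $\inf_x\Vol B_{g_0}(x,1)>0$. More generally, it suffices that $\mathcal R_{g_0}$ be bounded below and that $\nu(g_0,T+1)>-\infty$. Suppose that some complete Ricci flow $\tg$ on $[0,T]$ with $\tg(0)=g_0$ satisfies
\[
    |\Rm|_{\tg(t)}(x)\le a(t)^2\,b\bigl(d_{\tg(t)}(o,x)\bigr)^2
\]
for an admissible pair. Then $\tg$ is tame, and hence is the only complete Ricci flow on $[0,T]$ starting from $g_0$.
\end{corollary}

Thus, for such initial metrics, the curvature hypothesis in Lee's theorem is needed for only one of the two flows. We record three applications.

\begin{corollary}[Strong uniqueness]\label{cor:examples}
\ 
\begin{enumerate}
\item Let $(M^n,g_0)$ be complete with $\Vol B_{g_0}(x,1)\ge v>0$ for all $x$. Suppose that $n=3$ and $\Ric_{g_0}\ge-K$, or that $n\ge4$ and $\Rm_{g_0}+K\,\mathrm{Id}$ is weakly $\mathrm{PIC}1$. Then there is exactly one complete Ricci flow from $g_0$ on an interval $[0,T(n,K,v)]$.
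\item Let $g_0$ be complete with $\Ric_{g_0}=\lambda g_0$ and $|\Rm|_{g_0}+\inj_{g_0}^{-2}\le b(d_{g_0}(o,\cdot))^2$, where $b$ is as in \eqref{eq:osgood}. Then every complete Ricci flow from $g_0$ equals $(1-2\lambda t)g_0$.
\item Let $\tg$ be a K\"ahler--Ricci flow on $\mathbb C^k\times[0,T]$ that is uniformly equivalent to the Euclidean metric. Then every complete Riemannian Ricci flow from $\tg(0)$ agrees with $\tg$ on their common interval. In particular it is K\"ahler there.
\end{enumerate}
\end{corollary}

These results rest on the following local estimate. Perelman's theorem compares a flow with Euclidean space for a short time. Here the background is an arbitrary Ricci flow and the time is unrestricted.

\begin{theorem}[Finite propagation speed]\label{thm:speed}
For $n\ge2$ there is $\Lambda_0(n)>0$ with the following property. Let $(M^n,\tg(t))$ and $(N^n,g(t))$ be complete Ricci flows on $[0,T]$, and let $o\in M$ and $r,\rho>0$. Suppose that, for each $t\in[0,T]$,
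\[
    \inj_{\tg(t)}\ge\rho,\qquad |\tn^j\tRm|\le\rho^{-2-j}\quad(0\le j\le4)
    \qquad\text{on }B_{\tg(t)}(o,2r).
\]
Let $\varphi:B_{\tg(0)}(o,r)\to N$ be an embedding with $\varphi^*g(0)=\tg(0)$, and set $r(t):=r-\Lambda_0(\rho+t/\rho)$. Then $B_{\tg(t)}(o,r(t))\subset B_{\tg(0)}(o,r)$, and on $B_{\tg(t)}(o,r(t))$,
\[
    |\varphi^*g-\tg|_{\tg}^2+\rho^4|\varphi^*\Rm-\tRm|_{\tg}^2
    \le\exp\left(\frac{d_{\tg(t)}(o,\cdot)-r(t)}{\rho}\right).
\]
\end{theorem}

Since the competing flow may live on a different manifold, the method gives more than uniqueness. Every approximation of a tame flow by complete flows converges, whatever the approximating metrics look like far out.

\begin{theorem}[Continuous dependence]\label{thm:stability}
Let $\tg$ be a tame Ricci flow on $M^n\times[0,T]$, and let $(N_i^n,g_i(t))$ be complete Ricci flows on $[0,T_i]$ with $T_i\le T$. Let $U_1\subset U_2\subset\cdots$ be open sets covering $M$, and let $\varphi_i:U_i\to N_i$ be embeddings with $\varphi_i^*g_i(0)\to\tg(0)$ in $C^\infty_{\mathrm{loc}}(M)$. Then
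\[
    \varphi_i^*g_i(t)-\tg(t)\to0\quad\text{in }C^\infty_{\mathrm{loc}}(M),
    \quad\text{uniformly for }t\in[0,T_i].
\]
\end{theorem}

The condition on $b$ resembles T\"acklind's condition for the heat equation \cite{Tac36}, and it is exactly the right one for Theorem~\ref{thm:stability}.

\begin{theorem}[Optimality]\label{thm:sharp}
Let $n\ge2$ and let $b:[0,\infty)\to[1,\infty)$ be nondecreasing with $\int_0^\infty dr/b(r)<\infty$. Then there is a complete $n$-dimensional Ricci flow of bounded curvature which satisfies \eqref{eq:tame} with $a$ constant, and for which the conclusion of Theorem~\ref{thm:stability} is false.
\end{theorem}

We do not settle strong uniqueness for all complete initial metrics of bounded curvature. If the injectivity radius decays quickly, also on the universal cover, then Shi's solution \cite{Shi89} need not be tame. Theorem~\ref{thm:sharp} shows that this remaining case cannot be reached by an argument that also gives continuous dependence. It does not provide a counterexample to uniqueness, and on surfaces there is none \cite{Top15}.

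\medskip
\noindent\textbf{Strategy of the proof.}
Suppose that $\tg$ has bounded geometry at scale $\rho$, and that at some time $g$ is close to $\tg$ on a large ball. By the pseudolocality theorem of \cite{HP2}, the curvature of $g$ remains bounded on a slightly smaller ball for a time comparable to $\rho^2$. This bound is worse than the one we started with, so pseudolocality alone cannot be iterated at a fixed scale.

To recover the hypothesis we use the equations for the difference of the two flows in their common gauge. The differences of the curvature tensors satisfy parabolic inequalities, while the difference of the metrics satisfies ordinary differential inequalities. The use of such mixed systems for the Ricci flow is due to Kotschwar \cite{Kot10,Kot14}. With at least two derivatives included, the system closes pointwise without gradient terms, and the maximum principle applies. It shows that the difference decays exponentially with the distance from the boundary of the ball. After giving up a further distance comparable to $\rho$, we are back in the original situation. Thus each time step of length about $\rho^2$ costs a distance about $\rho$, which is the speed $1/\rho$ in Theorem~\ref{thm:speed}.

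For a tame flow we let $\rho$ grow during the iteration. Iterations of this shape, with a small loss of radius at each step, go back to Hochard \cite{Hoc16} and Simon and Topping \cite{ST21}, and were applied to linear inequalities by Lee and Tam \cite{LT22}. The radius follows a discrete version of $\dot r=-Ca(t)b(r)$. By \eqref{eq:osgood}, solutions of this equation cannot come in from infinity. The example in Theorem~\ref{thm:sharp} is modeled on Topping's contracting cusp \cite{Top12}.

\medskip
Manifolds are connected and have no boundary. Quantities with a tilde belong to $\tg$, and $\Rm$ is regarded as a tensor of type $(1,3)$. Unmarked norms are taken with respect to $\tg(t)$. Once $o\in M$ is fixed, we write
\[
    d_t(x):=d_{\tg(t)}(o,x),\qquad B_t(r):=\{d_t<r\},
\]
so that $B_t(r)$ is empty for $r\le0$. We set $\Box:=\partial_t-\Delta_{g(t)}$, and $*$ denotes a universal linear combination of contractions.

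Section~\ref{sec:prelim} collects local estimates and derives the system for the difference of two flows. Section~\ref{sec:speed} proves Theorem~\ref{thm:speed}. Theorems~\ref{thm:main}, \ref{thm:stability} and~\ref{thm:sharp} are proved in Section~\ref{sec:global}, and the corollaries in Section~\ref{sec:applications}.

\section{Local estimates and the difference of two flows}\label{sec:prelim}

\subsection{Curvature, injectivity radius and distance}

We use the following form of pseudolocality. It is \cite[Corollary~5.4]{HP2}, combined with the improvement from $|\Rm|\le1/t$ to a uniform bound in \cite[Theorem~3.1]{Chen09}. A derivation in this form is given in the proof of \cite[Lemma~2.1]{Pea26}.

\begin{theorem}[Huang--Peng]\label{thm:pseudo}
Given $n\ge2$ and $K,i_0,r>0$, there are $\tau_0,C>0$ with the following property. If $(N^n,g(t))$ is a complete Ricci flow on $[0,T]$, and
\[
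    |\Rm|_{g(0)}\le K,\qquad\inj_{g(0)}\ge i_0\qquad\text{on }B_{g(0)}(p,8r),
\]
then $|\Rm|_{g(t)}\le C$ on $B_{g(0)}(p,r)\times[0,\min\{T,\tau_0\}]$.
\end{theorem}

We also need two classical facts.

\begin{proposition}\label{prop:classical}
\ 
\begin{enumerate}
\item \textup{(Shi \cite{Shi89}, and Lu, see \cite[Theorem~3.29]{MT07}.)} Let $g(t)$ be a complete Ricci flow with $|\Rm|_{g(t)}\le K$ on $B_{g(0)}(p,r)\times[0,T]$, where $T\le1$. Then $|\nabla^j\Rm|_{g(t)}(p)\le Ct^{-j/2}$. If also $|\nabla^i\Rm|_{g(0)}\le K$ on this ball for all $i\le j$, then $|\nabla^j\Rm|_{g(t)}(p)\le C$. Here $C=C(n,j,K,r)$.
\item \textup{(Cheeger--Gromov--Taylor \cite{CGT82}.)} If $g$ is complete, $|\Rm|_g\le r^{-2}$ on $B_g(p,r)$ and $\Vol B_g(p,r)\ge vr^n$, then $\inj_g(p)\ge c(n)vr$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:balls}
There is $\tau_1(n)\in(0,1/2]$ with the following property. Let $\tg$ be a complete Ricci flow on $[t_0,t_1]$, where $t_1-t_0\le\tau_1\rho^2$. Suppose that $|\tRm|\le\rho^{-2}$ on $B_t(2r)$ for each $t$. Then, for each $t$,
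\[
    B_{t_0}(r)\subset B_t(2r)\qquad\text{and}\qquad d_{t_0}\le d_t+\rho\quad\text{on }B_t(r-\rho).
\]
\end{lemma}

\begin{proof}
We may take $\rho=1$ and $t_0=0$. Consider a curve from $o$ whose $\tg(0)$-length is less than $r$. As long as its length is less than $2r$, it lies in $B_t(2r)$, and the logarithm of its length grows at rate at most $C(n)$. The first assertion follows if $e^{C(n)\tau_1}<2$.

In particular $\tRic\le(n-1)\tau_1/t$ on $B_0(r)$. The shrinking balls lemma \cite[Corollary~3.3]{ST22} then gives $B_t(s-\beta(n)\tau_1)\subset B_0(s)$ for all $s\le r$. This proves the second assertion if $\beta(n)\tau_1\le1$.
\end{proof}

\subsection{The regularity scale of a tame flow}

Fix an integer $m\ge2$. We say that $\tg$ is \emph{$\rho$-regular} at $(x,t)$ if
\[
    \inj_{\tg(t)}(x)\ge\rho\qquad\text{and}\qquad|\tn^j\tRm|(x,t)\le\rho^{-2-j}\quad\text{for }0\le j\le m+2 .
\]
This condition is preserved when $\rho$ is decreased.

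\begin{lemma}\label{lem:regular}
Let $\tg$ be tame on $M\times[0,T]$.
\begin{enumerate}
\item There is an admissible pair $(\hat a,\hat b)$ such that $\tg$ is $(\hat a(t)\hat b(r))^{-1}$-regular on $B_t(2r)$ for all $r>0$ and $t\in(0,T]$.
\item For every $r>0$ there is $\rho_0\in(0,1]$ such that $\tg$ is $\rho_0$-regular on $B_t(2r)$ for all $t\in[0,T]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), put $R:=2r+2$ and
\[
    \sigma:=\frac1{\bigl(a(t/2)+t^{-1/2}\bigr)\,b(2R)}\le\min\{1,\sqrt t\},
    \qquad s_0:=t-\tau_1\sigma^2\ge\frac t2 .
\]
By \eqref{eq:tame}, $|\tRm|\le\sigma^{-2}$ on $B_s(2R)$ for each $s\in[s_0,t]$. By Lemma~\ref{lem:balls}, the same bound holds on $B_{s_0}(R)\times[s_0,t]$, and every $x\in B_t(2r)$ satisfies $B_{\tg(s_0)}(x,\sigma)\subset B_{s_0}(R)$. Proposition~\ref{prop:classical}(1), rescaled, gives $|\tn^j\tRm|(x,t)\le C_j\sigma^{-2-j}$. Also $\inj_{\tg(t)}(x)\ge\sigma$ by \eqref{eq:tame}. We can therefore take
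\[
    \hat a(t):=C(n,m)\bigl(a(t/2)+t^{-1/2}\bigr),\qquad\hat b(r):=b(4r+4),
\]
and this pair is admissible.

For (2), fix $t\in[0,T]$. The closure of $B_t(2r+1)$ is compact. By continuity of the metric on this set, $B_s(2r)\subset B_t(2r+1)$ for $s$ near $t$. Since $[0,T]$ is compact, all the balls $B_t(2r)$ lie in one compact subset of $M$. The assertion follows from smoothness of $\tg$ and Proposition~\ref{prop:classical}(2).
\end{proof}

\subsection{A closed system of inequalities}

Let $g$ and $\tg$ be Ricci flows on the same open set. Define
\[
    h:=g-\tg,\qquad T_j:=\nabla^j\Rm,\qquad\widetilde T_j:=\tn^j\tRm,\qquad S_j:=T_j-\widetilde T_j .
\]
We measure the difference at scale $\rho$ by
\[
    E_\rho:=\sum_{j=0}^m\left(\rho^{2j}|\tn^jh|^2+\rho^{2j+4}|S_j|^2\right).
\]
This quantity is invariant under simultaneous rescaling of $g$, $\tg$ and $\rho^2$. Moreover,
\begin{equation}\label{eq:scale}
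    E_{\rho'}\le(\rho'/\rho)^{2m+4}E_\rho\qquad\text{for }\rho'\ge\rho .
\end{equation}
At scale one we separate the two parts of the difference:
\[
    Q:=\sum_{j=0}^m|\tn^jh|^2,\qquad P:=\sum_{j=0}^m|S_j|_g^2 .
\]

\begin{lemma}\label{lem:system}
Suppose that, at some point of spacetime,
\[
    |\widetilde T_j|\le1\quad(j\le m+2),\qquad|T_j|_g\le K\quad(j\le m),\qquad Q\le\tfrac14 .
\]
Then, at that point, with $C=C(n,m,K)$,
\begin{equation}\label{eq:system}
    \partial_tQ\le C(P+Q),\qquad\Box P\le C(P+Q),
\end{equation}
and $C^{-1}E_1\le P+Q\le C\min\{E_1,1\}$.
\end{lemma}

\begin{proof}
Since $|h|\le1/2$, the norms defined by $g$ and $\tg$ are comparable. This gives the last assertion. The difference $A:=\nabla-\tn$ of the connections has the form $g^{-1}*\tn h$. Hence
\begin{equation}\label{eq:A}
    |g^{-1}-\tg^{-1}|+\sum_{i=0}^{m-1}|\tn^iA|\le C\sqrt Q .
\end{equation}

We have $\tn\nabla^l\Ric=\nabla^{l+1}\Ric+A*\nabla^l\Ric$. By induction, $\tn^j\Ric-\nabla^j\Ric$ is a sum of contractions of one factor $\nabla^l\Ric$, $l<j$, with at least one factor $\tn^iA$, $i<j$. Also $\nabla^j\Ric-\tn^j\tRic$ is a trace of $S_j$. It follows from \eqref{eq:A} that
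\[
    |\tn^j(\Ric-\tRic)|\le C\sqrt{P+Q}\qquad\text{for }j\le m .
\]
The variation formula for the connection of $\tg$ gives
\[
    \partial_t\tn^jh=-2\tn^j(\Ric-\tRic)+\sum_{i=1}^j\widetilde T_i*\tn^{j-i}h .
\]
Differentiating the norm adds terms $\tRic*\tn^jh*\tn^jh$. This proves the first inequality in \eqref{eq:system}.

For the second, recall that $\Box T_j=\sum_{i=0}^jT_i*T_{j-i}$, with contractions formed using $g$. The same formula holds for $\tg$. Subtracting, we find
\[
    \Box S_j=(\Delta_g-\Delta_{\tg})\widetilde T_j
    +\sum_{i=0}^j\bigl(T_i*_gT_{j-i}-\widetilde T_i*_{\tg}\widetilde T_{j-i}\bigr).
\]
The sum is bounded by $C\sqrt{P+Q}$. The first term equals
\[
    (g^{-1}-\tg^{-1})*\widetilde T_{j+2}
    +g^{-1}*\bigl(A*\widetilde T_{j+1}+\tn A*\widetilde T_j+A*A*\widetilde T_j\bigr).
\]
Since $m\ge2$, it is bounded by $C\sqrt Q$ in view of \eqref{eq:A}. Finally,
\[
    \Box|S_j|_g^2=2\langle\Box S_j,S_j\rangle_g-2|\nabla S_j|_g^2+\Ric*S_j*S_j\le C(P+Q).
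\]
Summing over $j$ completes the proof.
\end{proof}

\section{Finite propagation speed}\label{sec:speed}

In this section $(M^n,\tg(t))$ and $(N^n,g(t))$ are complete Ricci flows. An open set $U\subset M$ is identified with an open subset of $N$ by a fixed embedding. We say that $\mathcal P(t,r,\rho)$ holds if
\[
    B_t(r)\subset U\qquad\text{and}\qquad
    E_\rho(\cdot,t)\le\exp\left(\frac{d_t-r}{\rho}\right)\quad\text{on }B_t(r).
\]
This property is preserved when $r$ is decreased. The next proposition carries it forward by one time step and allows the scale to double.

\begin{proposition}\label{prop:step}
There are $\tau(n,m)\in(0,1)$ and $\Lambda(n,m)\ge10$ with the following property. Suppose that both flows are defined on $[t_0,t_1]$, where $t_1-t_0\le\tau\rho^2$, and that $\tg$ is $\rho$-regular on $B_t(2r)$ for each $t\in[t_0,t_1]$. If $\mathcal P(t_0,r,\rho)$ holds, then
\[
    \mathcal P(t,r-\Lambda\rho,\rho')\quad\text{holds for all }t\in[t_0,t_1]\text{ and }\rho'\in[\rho,2\rho].
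\]
\end{proposition}

\begin{proof}
We may assume that $\rho=1$, $t_0=0$ and $r>\Lambda$. All constants depend only on $n$ and $m$. We take $\tau\le\tau_1$. By Lemma~\ref{lem:balls}, $\tg$ is then $1$-regular on $B_0(r)\times[0,t_1]$.

\smallskip
\noindent\emph{Step 1. The difference stays bounded on $B_0(r-7)$.}
At time zero we have $E_1\le e^{-5}$ on $B_0(r-5)$. On this ball it follows that
\[
    \tfrac9{10}\tg(0)\le g(0)\le\tfrac{11}{10}\tg(0),\qquad|T_j|_{g(0)}\le C\quad(j\le m).
\]
Let $x\in B_0(r-6)$. The closed unit $\tg(0)$-ball about $x$ is a compact subset of $B_0(r-5)$. Hence, with the middle ball taken in $N$,
\[
    B_{\tg(0)}(x,s/2)\subset B_{g(0)}(x,s)\subset B_{\tg(0)}(x,1)\qquad\text{for }s\le\tfrac12 .
\]
Since $\tg$ is $1$-regular, $\Vol B_{g(0)}(x,s)\ge cs^n$ for these $s$. Proposition~\ref{prop:classical}(2) gives $\inj_{g(0)}\ge i_0$ on $B_0(r-6)$.

For $x\in B_0(r-7)$ we may now apply Theorem~\ref{thm:pseudo} on $B_{g(0)}(x,1/2)$, followed by Proposition~\ref{prop:classical}(1). If $\tau$ is small, we obtain
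\[
    |T_j|_g\le K\quad(j\le m)\qquad\text{on }B_0(r-7)\times[0,t_1].
\]
At each point of $B_0(r-7)$ we have $Q\le e^{-5}$ initially. By Lemma~\ref{lem:system}, $\partial_tQ\le C$ as long as $Q\le1/4$. After decreasing $\tau$, we have $Q\le1/4$ up to time $t_1$. Thus Lemma~\ref{lem:system} applies throughout $B_0(r-7)\times[0,t_1]$. In particular, there is a constant $C_1$ such that on this set
\begin{equation}\label{eq:step1}
\begin{gathered}
    \partial_tQ\le C_1(P+Q),\qquad\Box P\le C_1(P+Q),\\
    P+Q\le C_1,\qquad(P+Q)(\cdot,0)\le C_1e^{d_0-r}.
\end{gathered}
\end{equation}

\smallskip
\noindent\emph{Step 2. The difference decays away from the boundary.}
Let $w:=\cosh d_0$. The sectional curvature of $\tg(0)$ is at least $-1$ on $B_0(r)$. By Hessian comparison and Calabi's trick, each $x\in B_0(r-7)$ has a neighborhood carrying a smooth function $w_x\ge w$ such that, at $x$ and with respect to $\tg(0)$,
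\[
    w_x=w,\qquad|\tn w_x|\le w,\qquad\tn^2w_x\le2w\,\tg(0).
\]
On $B_0(r-7)\times[0,t_1]$ the metric $g(t)$ is comparable to $\tg(0)$. The difference of their connections is bounded, by \eqref{eq:A} and the bound on $\tn\tRic$. Therefore
\begin{equation}\label{eq:barrier}
    \Delta_{g(t)}w_x\le C_2w\qquad\text{at }x .
\end{equation}

Set $\lambda:=2C_1+C_2+1$ and
\[
    W:=4e^8C_1\,e^{\lambda t-r}w,\qquad\mathcal K:=\{d_0\le r-8\}.
\]
The set $\mathcal K$ is compact. Since $w\ge e^{d_0}/2$, it follows from \eqref{eq:step1} that $\max\{P,Q\}<W$ on $\mathcal K\times\{0\}$ and on $\{d_0=r-8\}\times[0,t_1]$.

We claim that $\max\{P,Q\}<W$ on $\mathcal K\times[0,t_1]$. If not, there is a first time $t^*>0$ at which equality holds at some point $x$, and $d_0(x)<r-8$. At $(x,t^*)$ we have $P+Q\le2W$. If $Q=W$ there, then
\[
    \lambda W=\partial_tW\le\partial_tQ\le2C_1W,
\]
which is impossible. If $P=W$ there, then $\partial_tP\ge\lambda W$. Also $P(\cdot,t^*)$ is touched from above at $x$ by $4e^8C_1e^{\lambda t^*-r}w_x$, so \eqref{eq:barrier} gives $\Delta_gP\le C_2W$. Hence
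\[
    (\lambda-C_2)W\le\Box P\le2C_1W,
\]
which is again impossible. This proves the claim, and so
\begin{equation}\label{eq:step2}
    E_1\le C_3e^{d_0-r}\qquad\text{on }\mathcal K\times[0,t_1].
\end{equation}

\smallskip
\noindent\emph{Step 3. Recovery of the hypothesis.}
Choose $\Lambda\ge10$ with $C_3e^{1-\Lambda}\le2^{-2m-4}$, and put $r':=r-\Lambda$. By Lemma~\ref{lem:balls}, $d_0\le d_t+1$ on $B_t(r')$. In particular $B_t(r')\subset\mathcal K\subset U$. For $\rho'\in[1,2]$, we conclude from \eqref{eq:scale} and \eqref{eq:step2} that on $B_t(r')$,
\[
    E_{\rho'}\le2^{2m+4}C_3e^{d_t+1-r}\le e^{d_t-r'}\le e^{(d_t-r')/\rho'}.
\]
This is $\mathcal P(t,r',\rho')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:speed}]
Take $m=2$ and $U=B_0(r)$. Since $E_\rho$ vanishes at time zero, $\mathcal P(0,r,\rho)$ holds. Given $t\in[0,T]$, let $k:=\lfloor t/(\tau\rho^2)\rfloor$. Applying Proposition~\ref{prop:step} $k+1$ times with $\rho'=\rho$, we obtain $\mathcal P(t,r-(k+1)\Lambda\rho,\rho)$. With $\Lambda_0:=\Lambda/\tau$ we have $(k+1)\Lambda\rho\le\Lambda_0(\rho+t/\rho)$. Hence $\mathcal P(t,r(t),\rho)$ holds, which proves the theorem.
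\end{proof}

\section{Continuous dependence and uniqueness}\label{sec:global}

\subsection{Iteration with a growing scale}

We keep the notation of Section~\ref{sec:speed}.

\begin{proposition}\label{prop:global}
Let $\tg$ be tame on $M\times[0,T]$, and let $m\ge2$ and $L>0$. There are $r_0,\rho_0>0$, depending only on $\tg$, $o$, $m$ and $L$, with the following property. If $(N,g(t))$ is a complete Ricci flow on $[0,T']$, with $0<T'\le T$, and $\mathcal P(0,r_0,\rho_0)$ holds, then for every $t\in[0,T']$,
\[
    B_t(L)\subset U\qquad\text{and}\qquad E_1\le e^{d_t-L}\quad\text{on }B_t(L-2m-4).
\]
\end{proposition}

\begin{proof}
Let $(a,b)$ now denote the pair given by Lemma~\ref{lem:regular}(1). By \eqref{eq:osgood}, we can choose $r_0>L$ such that
\begin{equation}\label{eq:r0}
    \int_L^{r_0}\frac{dr}{b(r+\Lambda)}>\Lambda\left(2+\frac4\tau\int_0^Ta(t)\,dt\right).
\end{equation}
Then choose $\rho_0\in(0,1]$ by applying Lemma~\ref{lem:regular}(2) with $r=r_0$. The condition \eqref{eq:r0} does not involve $\rho_0$, so it does not matter how small $\rho_0$ is.

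Starting from $t_0=0$, define
\[
    t_{k+1}:=t_k+\tau\rho_k^2,\qquad r_{k+1}:=r_k-\Lambda\rho_k .
\]
If $t_{k+1}\ge T'$ or $r_{k+1}\le0$, stop. Otherwise set
\[
    \theta_{k+1}:=\max\left\{\rho_0,\frac1{a(t_{k+1})b(r_{k+1})}\right\},
    \qquad\rho_{k+1}:=\min\{2\rho_k,\theta_{k+1}\},
\]
and continue. Put $\theta_0:=\rho_0$. The sequence $\theta_k$ is nondecreasing and at most $1$. Hence
\[
    \rho_k\le\theta_k\le1,\qquad\rho_k\le\rho_{k+1}\le2\rho_k .
\]
Since $\rho_k\ge\rho_0$, the construction stops. Let $\ell$ be the last index for which $\rho_\ell$ is defined.

We first estimate the total loss of radius. Call $k$ a doubling index if $k=0$ or $\rho_k=2\rho_{k-1}$. The value of $\rho_k$ at least doubles from one doubling index to the next, so these values have sum at most $2$. For any other $k\le\ell$ we have $\rho_k=\theta_k\ge(a(t_k)b(r_k))^{-1}$. Therefore
\[
    \frac{\rho_k}{b(r_k)}\le a(t_k)\rho_k^2\le4a(t_k)\rho_{k-1}^2
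    \le\frac4\tau\int_{t_{k-1}}^{t_k}a(t)\,dt .
\]
For $r\in[r_{k+1},r_k]$ we have $r+\Lambda\ge r_k$. Using also $b\ge1$ at the doubling indices, we obtain
\[
    \int_{r_{\ell+1}}^{r_0}\frac{dr}{b(r+\Lambda)}
    \le\Lambda\sum_{k=0}^\ell\frac{\rho_k}{b(r_k)}
    \le\Lambda\left(2+\frac4\tau\int_0^Ta(t)\,dt\right).
\]
By \eqref{eq:r0}, $r_{\ell+1}>L$. The construction has thus stopped because $t_{\ell+1}\ge T'$.

The flow $\tg$ is $\rho_k$-regular on $B_t(2r_k)$ for every $t\in[t_k,T]$. Indeed, $\rho_k\le\theta_k$. If $\theta_k=\rho_0$, this follows from the choice of $\rho_0$. Otherwise it follows from Lemma~\ref{lem:regular}(1) and the monotonicity of $a$. By induction, Proposition~\ref{prop:step} gives $\mathcal P(t_k,r_k,\rho_k)$ for all $k\le\ell$. It also gives $\mathcal P(t,r_{k+1},\rho_k)$, and hence $\mathcal P(t,L,\rho_k)$, for $t\in[t_k,\min\{t_{k+1},T'\}]$.

For such $t$, let $x\in B_t(L-2m-4)$ and put $D:=L-d_t(x)$. Since $D\ge2m+4$, the function $s\mapsto s^{2m+4}e^{-Ds}$ is nonincreasing on $[1,\infty)$. By \eqref{eq:scale},
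\[
    E_1(x,t)\le\rho_k^{-2m-4}e^{-D/\rho_k}\le e^{-D}.
\]
This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Fix a compact set $\mathcal C\subset M$, an integer $m\ge2$ and $\varepsilon>0$. The function $d_t(x)$ is bounded on $\mathcal C\times[0,T]$. Choose $L$ so large that $d_t<L-2m-4$ and $e^{d_t-L}\le\varepsilon$ on this set. Let $r_0,\rho_0$ be given by Proposition~\ref{prop:global}.

For large $i$, the closure of $B_0(r_0)$ lies in $U_i$. The quantity $E_{\rho_0}$ formed from $\varphi_i^*g_i(0)$ and $\tg(0)$ tends to zero uniformly on this closure. It is eventually less than $e^{-r_0/\rho_0}$, so $\mathcal P(0,r_0,\rho_0)$ holds. By Proposition~\ref{prop:global},
\[
    \sum_{j=0}^m\bigl|\tn^j(\varphi_i^*g_i-\tg)\bigr|^2\le\varepsilon
    \qquad\text{on }\mathcal C\times[0,T_i]
\]
for all large $i$. This proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
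If $\tg$ is tame, apply Theorem~\ref{thm:stability} with $N_i=U_i=M$, $\varphi_i=\mathrm{id}$, $g_i=g$ and $T_i=\min\{T,T'\}$. In the general case, lift both flows to the given covering space. The lift of $g$ is complete, so the two lifts agree. Hence $g=\tg$.
\end{proof}

\subsection{Optimality of the growth condition}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
It suffices to treat $n=2$, since we may take products with $\mathbb R^{n-2}$. For a small $\lambda>0$, let
\[
    f(s):=\lambda\int_{\mathbb R}\frac{\sech(s-u)}{b(|u|/2)}\,du,
    \qquad g_0:=ds^2+f(s)^2d\theta^2\quad\text{on }M:=\mathbb R\times S^1 .
\]
Let $o$ be a point with $s=0$. The first two derivatives of $\sech$ are bounded in absolute value by $\sech$, so $|f'|,|f''|\le f$. Thus $g_0$ is complete and its Gauss curvature lies in $[-1,1]$. Since $1/b$ is integrable, the area $\mathcal A$ of $g_0$ is finite. We fix $\lambda$ so that $f\le1$ and $\mathcal A\le1$. Integrating over a unit interval with endpoint $s$, on the side toward the origin, we also get
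\[
    f(s)\ge\frac c{b(|s|/2)} .
\]

Let $\tg$ be Shi's solution \cite{Shi89} from $g_0$. Choose $T\le\mathcal A/(16\pi)$ so small that
\[
    |\widetilde{\mathcal R}|\le4,\qquad\tfrac14g_0\le\tg(t)\le4g_0\qquad\text{on }M\times[0,T].
\]
For $x=(s,\theta)$, the ball $B_{\tg(t)}(x,1)$ contains $B_{g_0}(x,1/2)$, so its area is at least $cf(s)$. Moreover $|s|\le2d_t(x)$. By volume comparison and Proposition~\ref{prop:classical}(2),
\[
    \inj_{\tg(t)}(x)\ge cf(s)\ge\frac{c'}{b(d_t(x))}.
\]
Hence \eqref{eq:tame} holds with $a$ constant. The curvature bound also gives
\begin{equation}\label{eq:area}
    \Area_{\tg(t)}(M)\ge e^{-4t}\mathcal A\ge\mathcal A-4t .
\end{equation}

Now cap off both ends of $U_i:=(-i,i)\times S^1$ by smooth discs of area less than $1/i$. This produces metrics $g_i(0)$ on $S^2$ which contain $(U_i,g_0)$ isometrically and whose areas tend to $\mathcal A$. A Ricci flow on $S^2$ loses area at the rate $8\pi$ and exists until the area vanishes \cite{Ham88,Chow91}. For large $i$ the flows $g_i(t)$ therefore exist on $[0,T]$, and their areas tend to $\mathcal A-8\pi t$. If $g_i(t)\to\tg(t)$ locally uniformly on $M$ for some $t>0$, then $\Area_{\tg(t)}(M)\le\mathcal A-8\pi t$. This contradicts \eqref{eq:area}.
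\end{proof}

\section{Strong uniqueness}\label{sec:applications}

We deduce the two corollaries by checking that the relevant flows are tame.

\begin{proof}[Proof of Corollary~\ref{cor:noncollapsed}]
We first check that the first set of hypotheses implies the second. Under a Ricci lower bound and a lower bound on the volumes of unit balls, the Sobolev inequality of Varopoulos \cite[Theorem~3.2]{Heb99} states that
\[
    \|u\|_{n/(n-1)}\le C_S\bigl(\|\nabla u\|_1+\|u\|_1\bigr)\qquad\text{for }u\in C_c^\infty(M).
\]
Let $\phi\in C_c^\infty(M)$ with $\|\phi\|_2=1$, let $s>0$, and put $y:=\sqrt s\,\|\nabla\phi\|_2$. By Jensen's inequality,
\[
    \int_M\phi^2\log\phi^2\le n\log\|\phi^2\|_{n/(n-1)}\le n\log\bigl(C_S(2ys^{-1/2}+1)\bigr).
\]
If $\mathcal R_{g_0}\ge-K$, Perelman's functional therefore satisfies
\[
    \mathcal W(g_0,\phi,s)\ge4y^2-n\log\bigl(C_S(2y+\sqrt s)\bigr)-Ks-n-\frac n2\log(4\pi).
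\]
The right side is bounded below for $y\ge0$ and $0<s\le T+1$. Hence $\nu(g_0,T+1)>-\infty$.

Now assume the second set of hypotheses. By \cite[Corollary~3.6]{HP1}, every complete Ricci flow whose initial scalar curvature is bounded below satisfies $\mu(\tg(t),s)\ge\mu(\tg(0),t+s)$. Thus
\[
    \nu(\tg(t),1)\ge\nu(g_0,T+1)\qquad\text{for all }t\in[0,T].
\]
Given $x\in M$ and $t>0$, put $\sigma:=\bigl(a(t)b(d_t(x)+1)\bigr)^{-1}\le1$. Then $|\tRm|\le\sigma^{-2}$ on $B_{\tg(t)}(x,\sigma)$. By Perelman's noncollapsing argument \cite[Section~4]{Per02}, see also \cite[Theorem~3.3]{Wang18}, this ball has volume at least $\kappa\sigma^n$, where $\kappa>0$ depends only on $n$ and $\nu(g_0,T+1)$. Proposition~\ref{prop:classical}(2) gives $\inj_{\tg(t)}(x)\ge c\sigma$. So \eqref{eq:tame} holds with the admissible pair $(Ca,b(\cdot+1))$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
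(1) Under these hypotheses there is a complete Ricci flow from $g_0$ on an interval $[0,T(n,K,v)]$ with $|\Rm|\le C/t$. This is proved in \cite{Hoc16,ST21} for $n=3$ and in \cite{Lai19} for $n\ge4$. In both cases $\Ric_{g_0}$ is bounded below, so uniqueness follows from Corollary~\ref{cor:noncollapsed}.

(2) On any interval $[0,T]$ where $1-2\lambda t>0$, the flow $(1-2\lambda t)g_0$ satisfies \eqref{eq:tame} with $a$ constant and $b(r)$ replaced by $b(Cr)$. Theorem~\ref{thm:main} applies on each such interval. If $\lambda>0$, a flow that equals $(1-2\lambda t)g_0$ for $t<1/(2\lambda)$ cannot be continued to $t=1/(2\lambda)$.

(3) By the interior estimate of Sherman and Weinkove \cite[Theorem~1.1]{SW12}, a K\"ahler--Ricci flow that is uniformly equivalent to the Euclidean metric on a unit ball satisfies $|\Rm|\le C(1+t^{-1})$ on the concentric ball of half the radius. Applying this at every point gives $|\tRm|\le C/t$ on $\mathbb C^k\times(0,T]$. Uniform equivalence also gives $\Vol B_{\tg(t)}(x,r)\ge cr^{2k}$ for all $r>0$. By Proposition~\ref{prop:classical}(2), $\inj_{\tg(t)}\ge c\sqrt t$. Hence $\tg$ is tame, and the assertion follows from Theorem~\ref{thm:main}.
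\end{proof}

\begin{thebibliography}{99}

\bibitem{BCW19} R.~Bamler, E.~Cabezas-Rivas and B.~Wilking, \emph{The Ricci flow under almost non-negative curvature conditions}, Invent. Math. \textbf{217} (2019), 95--126.

\bibitem{CGT82} J.~Cheeger, M.~Gromov and M.~Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982), 15--53.

\bibitem{Chen09} B.-L.~Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. \textbf{82} (2009), 363--382.

\bibitem{CZ06} B.-L.~Chen and X.-P.~Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. \textbf{74} (2006), 119--154.

\bibitem{Chow91} B.~Chow, \emph{The Ricci flow on the 2-sphere}, J. Differential Geom. \textbf{33} (1991), 325--334.

\bibitem{Ham82} R.~S.~Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982), 255--306.

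\bibitem{Ham88} R.~S.~Hamilton, \emph{The Ricci flow on surfaces}, Contemp. Math. \textbf{71} (1988), 237--262.

\bibitem{Heb99} E.~Hebey, \emph{Nonlinear analysis on manifolds: Sobolev spaces and inequalities}, Courant Lecture Notes in Mathematics, vol.~5, 1999.

\bibitem{Hoc16} R.~Hochard, \emph{Short-time existence of the Ricci flow on complete, non-collapsed 3-manifolds with Ricci curvature bounded from below}, arXiv:1603.08726.

\bibitem{HP1} S.~Huang and Z.~Peng, \emph{Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.

\bibitem{HP2} S.~Huang and Z.~Peng, \emph{Local entropy and pseudolocality for complete Ricci flows}, arXiv:2612.05623.

\bibitem{Kot10} B.~Kotschwar, \emph{Backwards uniqueness for the Ricci flow}, Int. Math. Res. Not. (2010), 4064--4097.

\bibitem{Kot14} B.~Kotschwar, \emph{An energy approach to the problem of uniqueness for the Ricci flow}, Comm. Anal. Geom. \textbf{22} (2014), 149--176.

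\bibitem{Kot17} B.~Kotschwar, \emph{Short-time persistence of bounded curvature under the Ricci flow}, Math. Res. Lett. \textbf{24} (2017), 427--447.

\bibitem{Lai19} Y.~Lai, \emph{Ricci flow under local almost non-negative curvature conditions}, Adv. Math. \textbf{343} (2019), 353--392.

\bibitem{Lee25} M.-C.~Lee, \emph{Uniqueness of Ricci flow with scaling invariant estimates}, arXiv:2503.20292.

\bibitem{LT22} M.-C.~Lee and L.-F.~Tam, \emph{Some local maximum principles along Ricci flows}, Canad. J. Math. \textbf{74} (2022), 329--348.

\bibitem{MT07} J.~Morgan and G.~Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Mathematics Monographs, vol.~3, 2007.

\bibitem{Pea26} L.~T.~Peachey, \emph{Complete Riemannian manifolds admitting no complete Ricci flow}, arXiv:2612.26535.

\bibitem{Per02} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

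\bibitem{SW12} M.~Sherman and B.~Weinkove, \emph{Interior derivative estimates for the K\"ahler--Ricci flow}, Pacific J. Math. \textbf{257} (2012), 491--501.

\bibitem{Shi89} W.-X.~Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. \textbf{30} (1989), 223--301.

\bibitem{ST21} M.~Simon and P.~M.~Topping, \emph{Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces}, Geom. Topol. \textbf{25} (2021), 913--948.

\bibitem{ST22} M.~Simon and P.~M.~Topping, \emph{Local control on the geometry in 3D Ricci flow}, J. Differential Geom. \textbf{122} (2022), 467--518.

\bibitem{Tac36} S.~T\"acklind, \emph{Sur les classes quasianalytiques des solutions des \'equations aux d\'eriv\'ees partielles du type parabolique}, Nova Acta Soc. Sci. Upsal. (4) \textbf{10} (1936), no.~3.

\bibitem{Top12} P.~M.~Topping, \emph{Uniqueness and nonuniqueness for Ricci flow on surfaces: reverse cusp singularities}, Int. Math. Res. Not. (2012), 2356--2376.

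\bibitem{Top15} P.~M.~Topping, \emph{Uniqueness of instantaneously complete Ricci flows}, Geom. Topol. \textbf{19} (2015), 1477--1492.

\bibitem{Wang18} B.~Wang, \emph{The local entropy along Ricci flow, Part A: the no-local-collapsing theorems}, Camb. J. Math. \textbf{6} (2018), 267--346.

\end{thebibliography}

\end{document}
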